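# Completions of the quantum hypergroup of an ergodic action, and the failure of reduced character density

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Ro attached a compact quantum hypergroup to every ergodic action of a compact quantum group. He left open whether its reduced completions exhaust the corresponding cotensor products. We prove that the von Neumann completion always does, and that the C\*-completion does under coamenability but not in general. The counterexample answers Woronowicz's 1987 question on the density of characters negatively for reduced C\*-algebras. The same construction gives a finitely generated group without Roe's invariant translation approximation property.

## 1. Introduction

All C\*-tensor products are minimal, and $C(\mathbb G)$ always denotes the reduced algebra.

### Known results

Let $\alpha$ be an ergodic action of a compact quantum group $\mathbb G$ on $L^\infty(\mathbb X)$, and let $\bar\alpha$ be the conjugate left action. Write $\mathcal O_\square\subset C_\square\subset L^\infty_\square$ for the algebras of solutions of
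$$(\alpha\otimes\mathrm{id})(z)=(\mathrm{id}\otimes\bar\alpha)(z)$$
in $\mathcal O(\mathbb X)\odot\mathcal O(\bar{\mathbb X})$, $C(\mathbb X)\otimes C(\bar{\mathbb X})$ and $L^\infty(\mathbb X)\bar\otimes L^\infty(\bar{\mathbb X})$ respectively. Let $C_{\mathcal O}$ and $L^\infty_{\mathcal O}$ be the norm and σ-weak closures of $\mathcal O_\square$.

De Ro [DR] proves that $\mathcal O_\square$ is a compact quantum hypergroup. He extends its structure to a universal completion $C^u$ and, apart from the counit, to $C_{\mathcal O}$ and $L^\infty_{\mathcal O}$. His Theorem 6.2 shows that the following conditions, which define *coamenability* of the hypergroup, are equivalent:

- $L^\infty(\mathbb X)$ is $\mathbb G$-injective;
- the counit is bounded on $C_{\mathcal O}$;
- the map $C^u\to C_{\mathcal O}$ is an isomorphism.

A general operator algebraic framework for quantum hypergroups has since been given in [AV].

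De Ro leaves open whether $L^\infty_{\mathcal O}=L^\infty_\square$ and whether $C_{\mathcal O}=C_\square$ [DR, §4.2 and Remark 5.5]. He notes the first equality under a traciality or modular invariance hypothesis.

The second equality contains the reduced case of a question of Woronowicz [Wo, after Proposition 5.11]: is the span of the characters norm dense in the algebra of *cocommutative* elements, those with $\Delta(x)=\Delta^{\mathrm{op}}(x)$? The following is known.

- Norm density holds in the reduced algebra for Kac type (Lemeux [Le]).
- Weak\* density holds in $L^\infty(\mathbb G)$ for every $\mathbb G$ (Alaghmandan–Crann [AC, Theorem 3.7]).
- Norm density can fail in the universal algebra (Han [Ha]). Han's example is of Kac type, and his element vanishes in the reduced algebra.

Han quotes [AC, Corollary 3.8] as asserting norm density in every reduced algebra. However, the introduction of the arXiv version of [AC] claims only weak\* density in general, and [DR] treats norm density as open. Theorem B shows that the assertion as quoted is false.

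### New results

**Theorem A.** For every ergodic action of a compact quantum group $\mathbb G$:

1. $L^\infty_{\mathcal O}=L^\infty_\square$. Thus De Ro's W\*-hypergroup, with its unitary antipode and scaling group, is the whole cotensor product.
2. If the hypergroup is coamenable, or if $\mathbb G$ is of Kac type, then $C_{\mathcal O}=C_\square$. This algebra is then the range of a conditional expectation on $C(\mathbb X)\otimes C(\bar{\mathbb X})$.
3. The hypergroup is coamenable if and only if $C^u\to C_\square$ is an isomorphism, if and only if the convolution algebra $(L^\infty_\square)_*$ has a bounded approximate identity.

The main result is that some hypothesis is necessary in (2).

**Theorem B.** There is a compact matrix quantum group $\mathbb K$ such that:

1. $C(\mathbb K)$ contains a cocommutative positive contraction at distance at least $1/2$ from the span of the characters.
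2. There is $y\in L^\infty(\mathbb K)\setminus C(\mathbb K)$ with $\Delta(y)\in C(\mathbb K)\otimes C(\mathbb K)$.
3. $C_{\mathcal O}\ne C_\square$ for the translation actions of both $\mathbb K$ and $\mathbb K^{\mathrm{op}}\times\mathbb K$ on $L^\infty(\mathbb K)$.

For a discrete group $G$, let $C_u^*(G)=C^*(\ell^\infty(G),\lambda(G))$ be its uniform Roe algebra and $LG$ its von Neumann algebra. The group has the *invariant translation approximation property* if $C_u^*(G)\cap LG=C_r^*(G)$ [Ro, Chapter 11]. Groups with the Haagerup–Kraus approximation property have it [Za]. A stronger version with operator space coefficients fails for $SL_3(\mathbb Z)$ [KU]. I know of no earlier counterexample to the property itself.

**Theorem C.** There is a finitely generated group $G$ with $C_u^*(G)\cap LG\neq C_r^*(G)$.

Both counterexamples come from one construction. Call a unital inclusion of C\*-algebras $D\subset B$ *obstructed* if there are unitaries $w_1,w_2\in D$ such that $D$ has a state invariant under both $\operatorname{Ad}w_1$ and $\operatorname{Ad}w_2$, while $B$ has no such state.

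**Theorem D.** Let $D\subset B$ be obstructed. There exist:

- a finitely generated group $\Gamma$ and a $\Gamma$-set $I$ with finitely many orbits;
- projections $p,p_1,p_2,\ldots\in\mathbb C\Gamma$, central in $\mathcal A=B^{\otimes I}\rtimes_r\Gamma$, with $\sum_np_n=p$ strongly in $L\Gamma$;
- a positive contraction $x\in D^{\otimes I}\rtimes_r\Gamma$ and an element $z\in p\mathcal A$,

such that
$$p_nz=\begin{cases}p_nx&n\text{ odd},\\0&n\text{ even},\end{cases}\qquad \operatorname{dist}(z,D^{\otimes I}\rtimes_r\Gamma)\ge\tfrac12 .$$
The same $\Gamma,I,p,p_n$ can be used for finitely many given inclusions.

In any representation of $\mathcal A$ whose restriction to $\Gamma$ extends normally to $L\Gamma$, it follows that
$$z=Qx,\qquad Q=\sum_{n\text{ odd}}p_n\in L\Gamma. \tag{1.1}$$

The idea is to build a positive element $H\in D^{\otimes I}\rtimes_r\Gamma$ whose spectrum near zero, in the summand $p_n$, comes from a single expander $\Theta_n$. An element of $B$ detects the parity of $n$ on states of low energy. Elements of $D^{\otimes I}\rtimes_r\Gamma$ asymptotically cannot.

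Several ingredients have precedents. Operators supported on expanders go back to [HLS], lamp variables selecting subgraphs appear in [LNW], and random signings of expanders appear in [BL].

## 2. Proof of Theorem A

We use the notation of [DR, §2]. The finite-dimensional spectral subspace $\mathcal O(\mathbb X)_\pi$ is spanned by elements $X_\pi(\mu,\xi)$, and its counterpart in $\mathcal O(\bar{\mathbb X})$ by elements $Y_\pi(\xi,\nu)$. The algebra $\mathcal O_\square$ is spanned by
$$Z_\pi(\mu,\nu)=\sum_jX_\pi(\mu,e_j)\otimes Y_\pi(e_j,\nu).$$
Its coproduct and counit are
$$\Delta Z_\pi(\mu,\nu)=\sum_jZ_\pi(\mu,f_j)\otimes Z_\pi(f_j,\nu),\qquad \epsilon(Z_\pi(\mu,\nu))=\langle\mu,\nu\rangle,$$
where $(e_j)$ and $(f_j)$ are orthonormal bases. Let $\xi_0$ be the GNS vector of the faithful normal state $\varphi=\varphi_{\mathbb X}\otimes\varphi_{\bar{\mathbb X}}$.

**(1)** Let $F\subset\operatorname{Irr}(\mathbb G)$ be finite and closed under conjugation. Let $\omega_F\in L^1(\mathbb G)$ equal the counit on coefficients of members of $F$ and vanish on the other irreducible coefficients. Then $P_F=(\mathrm{id}\otimes\omega_F)\alpha$ is the projection onto $\bigoplus_{\pi\in F}\mathcal O(\mathbb X)_\pi$. It is equivariant and \*-preserving, and it induces the orthogonal projection on $L^2(\mathbb X)$.

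For $z\in L^\infty_\square$, put $z_F=(P_F\otimes\mathrm{id})z$. Equivariance gives $z_F\in L^\infty_\square$. The cotensor equation gives
$$z_F=\big(\mathrm{id}\otimes(\omega_F\otimes\mathrm{id})\bar\alpha\big)(z).$$
Both legs of $z_F$ are therefore algebraic, so $z_F\in\mathcal O_\square$. As $F$ increases,
$$z_F\xi_0\to z\xi_0,\qquad z_F^*\xi_0=(z^*)_F\xi_0\to z^*\xi_0. \tag{2.1}$$

Represent $N=L^\infty_{\mathcal O}\subset M=L^\infty_\square$ on $\overline{M\xi_0}$. By (2.1), $\xi_0$ is cyclic and separating for both algebras, and their closed Tomita operators coincide. So they have the same modular conjugation $J$, and
$$N'=JNJ\subset JMJ=M'\subset N'.$$
Hence $N=M$.

**(2)** Put $A=C(\mathbb X)\otimes C(\bar{\mathbb X})$. Let $\theta$ be the ucp map of [DR, Proposition 4.5], which satisfies $\theta(U_\pi(\xi,\eta))=\sum_jY_\pi(\xi,f_j)\otimes X_\pi(f_j,\eta)$. Then $\Phi=((\mathrm{id}\otimes\theta)\alpha)\otimes\mathrm{id}$ is a ucp map $A\to C_{\mathcal O}\otimes A$, since
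$$\Phi(X_\pi(\mu,\xi)\otimes b)=\sum_jZ_\pi(\mu,f_j)\otimes X_\pi(f_j,\xi)\otimes b .$$

In the coamenable case, extend $\epsilon$ to a state $\tilde\epsilon$ on $A$. The ucp map $\mathsf E=(\mathrm{id}\otimes\tilde\epsilon)\Phi:A\to C_{\mathcal O}$ fixes $\mathcal O_\square$ and commutes with every $P_F\otimes\mathrm{id}$. For $z\in C_\square$ we get $\mathsf E(z)_F=\mathsf E(z_F)=z_F$ for all $F$. Thus $z=\mathsf E(z)\in C_{\mathcal O}$.

In the Kac case, the modular groups act only on the variables $\mu,\nu$ of $X_\pi(\mu,\xi)$ and $Y_\pi(\xi,\nu)$ [DR, §2.1]. So the modular group of $\varphi$ preserves $L^\infty_{\mathcal O}$, and Takesaki's theorem gives a $\varphi$-preserving expectation $\mathsf E$ onto it. An algebraic tensor is orthogonal to the $Z_\pi(\mu,\nu)$ for all but finitely many $\pi$, so $\mathsf E(A)\subset C_{\mathcal O}$. By (1), $\mathsf E$ fixes $C_\square$.

**(3)** The first equivalence follows from (2) and [DR, Theorem 6.2]. Given (1), the second follows by the standard quantum group argument (cf. [BT]), which we recall.

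The maps $\omega\mapsto\hat\omega(\pi)=[\omega(Z_\pi(f_j,f_k))]_{j,k}$ are homomorphisms from $M_*$ to matrix algebras. They are onto, and by (1) they separate points. The functionals $\varphi(a\,\cdot)$, $a\in\mathcal O_\square$, have finitely supported transforms, and they are dense in $M_*$ by (2.1).

Hence a bounded net $(\omega_i)$ is an approximate identity exactly when $\hat\omega_i(\pi)\to1$ for all $\pi$, that is, when $\omega_i\to\epsilon$ on $\mathcal O_\square$. Such a net makes $\epsilon$ bounded. Conversely, a bounded $\epsilon$ extends to a state on $M$, which is a weak\* limit of normal states. ∎

## 3. Graphs and groups

Fix a prime $d\ge37$ with $d\equiv1\pmod4$. The objects of this section are constructed from $d$ alone.

### 3.1. Labelled expanders

By [LPS], there are connected bipartite $(d+1)$-regular finite graphs $\Theta_n$ with second largest eigenvalue at most $2\sqrt d$, girth $g_n\to\infty$, and diameter $O(g_n)$. Let $V_n$ be the vertex set. Pass to a subsequence so that $g_1\ge12$ and $g_{n+1}\ge g_n+6$.

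Choose a perfect matching of $\Theta_n$, and delete its edges to obtain a $d$-regular graph $\Theta'_n$. Its second largest eigenvalue is at most $2\sqrt d+1\le d/2$. In particular, $\Theta'_n$ is connected.

A *labelling* orients the edges and assigns them letters from a finite alphabet. An edge traversed backwards reads the inverse letter. The labelling is *reduced* if non-backtracking paths read reduced words. For a bounded-degree sequence with the above girth and diameter properties, Osajda's theorem [Os, Theorem 2.7] (see also [EG]) gives a reduced labelling such that:

> **(SC)** A non-backtracking path of length at least $g_n/6$ in $\Theta_n$ is the only path in $\bigsqcup_m\Theta_m$ with its label.

We modify this labelling in three steps.

1. Orient all edges from the first side of the bipartition to the second. Label an edge of $\Theta'_n$ by the triple of old letters read, in this direction, on that edge and on the matching edges at its initial and terminal vertices. Let $S$ be the finite alphabet of triples, and $\mathbb F$ the free group on $S$.
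2. For $y\in V_n$, let $\mathcal W_n^r(y)\subset\mathbb F$ be the set of reduced words of length at most $r$ readable from $y$ in $\Theta'_n$. Pass to a subsequence, and renumber, so that for every $r$ the distribution of $\mathcal W_n^r(y)$ for uniformly random $y\in V_n$ converges.
3. Label all matching edges of $\Theta_n$ by a new letter $a_1$ if $n$ is odd, and by a new letter $a_2$ if $n$ is even.

The new labelling is reduced. Matching edges are never adjacent, so the new label of a non-backtracking path of length at least two determines its old label. Thus (SC) still holds.

### 3.2. Small cancellation

Define
$$\Lambda_0=\langle S\mid\text{labels of closed paths in the }\Theta'_n\rangle,$$
$$\Lambda_1=\langle S,a_1,a_2\mid\text{labels of closed paths in the }\Theta_n\rangle.$$
Their Cayley graphs are bipartite, and there is a natural homomorphism $\iota:\Lambda_0\to\Lambda_1$. A *copy of level $n$* is a label-preserving map $\Theta'_n\to\operatorname{Cay}(\Lambda_0)$, respectively $\Theta_n\to\operatorname{Cay}(\Lambda_1)$.

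By (SC), both presentations satisfy the graphical $C'(1/6)$ condition. We use three standard consequences.

- **(F1)** Every copy is an isometric embedding [ACGH, Lemma 2.4].
- **(F2)** Every word representing the identity bounds a van Kampen diagram whose faces read simple cycles of the defining graph and whose interior arcs are pieces [Gr, §2.3]. A *piece* is a labelled path occurring in two different places in the defining graph.
- **(F3)** The presentation whose relators are the cyclically reduced labels of free bases of the fundamental groups of the components is aspherical [Gr, §1.2].

The next lemma is part of Strebel's classification of bigons [St]. We include the proof.

**Lemma 3.1.** In either Cayley graph, suppose two geodesics with the same initial and terminal vertices form a simple cycle. Then some copy, of level $n$ say, contains a terminal segment of each, of length greater than $g_n/3$.

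*Proof.* Take a diagram as in (F2). It is a disc, since its boundary is simple. If it has one face, we are done.

Otherwise suppress the vertices of degree two, so that all degrees are at least three. Let $e(\Pi)$ and $i(\Pi)$ count the exterior and interior arcs of a face $\Pi$. Then $i(\Pi)\ge e(\Pi)$, and Euler's formula gives
$$\sum_\Pi\big(6-2e(\Pi)-i(\Pi)\big)=6+2\sum_v(\deg v-3)\ge6.$$

Each interior arc of $\Pi$ is shorter than $|\partial\Pi|/6$. So faces with $e=0$ contribute at most zero, as do faces with $e\ge2$. If $e=1$ and the exterior arc lies within one of the two geodesics, that arc has length at most $|\partial\Pi|/2$. Then $i\ge4$, and the contribution is again at most zero.

Any remaining face has $e=1$, contains a corner of the bigon inside its exterior arc, and contributes at most three. So there are exactly two such faces, one for each corner, and both have $i=1$.

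At the terminal corner, the exterior arc consists of terminal segments of the two geodesics. Their lengths sum to more than $5|\partial\Pi|/6$, and each is at most $|\partial\Pi|/2$. Each therefore exceeds $|\partial\Pi|/3\ge g_n/3$, where $n$ is the level of the copy containing $\partial\Pi$. ∎

**Lemma 3.2.** The graph $\operatorname{Cay}(\Lambda_0)$ has a spanning tree $\mathsf T$ and pairwise disjoint vertex sets $W_R\subset R$, indexed by the copies $R$, with the following property. Every edge outside $\mathsf T$ is an edge of some $R$ and has both endpoints in $W_R$.

*Proof.* Choose a spanning tree in which the path $\gamma_v$ from $1$ to each vertex $v$ is geodesic. For $R$ of level $n$, let $W_R$ consist of those $v$ for which $R$ contains a terminal segment of $\gamma_v$ of length at least $g_n/6$.

Suppose $v\in W_R\cap W_{R'}$. The shorter of the two segments lies in both copies, and by (SC) its two preimages coincide. Label-preserving maps from a connected graph that agree at one vertex are equal, so $R=R'$.

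Let $e\notin\mathsf T$ join $v'$ to $v$. By bipartiteness we may assume $|v|=|v'|+1$. After deleting their common initial part, the geodesics $\gamma_v$ and $\gamma_{v'}e$ form a simple cycle. The copy $R$ given by Lemma 3.1 contains $e$. Since $g_n/3-1\ge g_n/6$, both $v$ and $v'$ lie in $W_R$. ∎

Choose a base vertex in each $V_n$. Identify $V_n$ with a subset of $\Lambda_0$ through the copy sending that vertex to $1$. Put $\mathsf A=\{a_1^{\pm1},a_2^{\pm1}\}$, and write $ya=\iota(y)a\in\Lambda_1$ for $y\in\Lambda_0$ and $a\in\mathsf A$.

**Lemma 3.3.** The map $V_n\times\mathsf A\to\Lambda_1$, $(y,a)\mapsto ya$, is injective.

*Proof.* The restriction $\iota|_{V_n}$ is the vertex map of a copy of $\Theta_n$, so (F1) applies to it. A shortest cycle in $\operatorname{Cay}(\Lambda_1)$ consists of two geodesics. By Lemma 3.1, there is therefore no cycle of length at most four.

A coincidence $ya=y'a'$ between distinct pairs forces $a\ne a'$. It gives a non-backtracking path labelled $aa'^{-1}$ from $\iota(y)$ to $\iota(y')$. This is the unique geodesic between these vertices, so it lies in $\Theta_n$ by (F1). But two matching edges cannot be adjacent. ∎

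### 3.3. A central extension

Let $Z=\bigoplus_{j\ge0}\mathbb Z/2$, written multiplicatively with basis $\epsilon_0,\epsilon_1,\ldots$. For $n\ge1$ put
$$Z_n=\langle\epsilon_1,\ldots,\epsilon_{n-1},\epsilon_0\epsilon_n\rangle.$$
These subgroups generate $Z$, and
$$\epsilon_0\in Z_nZ_m\qquad(n\ne m). \tag{3.1}$$

Let $c_n$ be a function from the edges of $\Theta'_n$ to $Z_n$. For a character $\sigma$ of $Z_n$ and a Hilbert-space-valued function $\eta$ on $V_n$, put
$$\mathcal E_{n,\sigma}(\eta)=\frac1d\sum_{e=(y,y')\in\Theta'_n}\|\eta(y)-\sigma(c_n(e))\eta(y')\|^2 .$$
This is at most $2\|\eta\|^2$. If $P$ is the projection onto the constant functions, the spectral gap gives
$$\mathcal E_{n,1}(\eta)\ge\tfrac12\|(1-P)\eta\|^2. \tag{3.2}$$

**Lemma 3.4.** One can choose $c_n$ so that $\mathcal E_{n,\sigma}(\eta)\ge\|\eta\|^2/32$ for all $\eta$ and all nontrivial characters $\sigma$ of $Z_n$.

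*Proof.* Choose the values of $c_n$ independently and uniformly. Fix $\sigma\ne1$ and $s:V_n\to\{\pm1\}$. Each of the $d|V_n|/2$ edges satisfies $s(y)\ne\sigma(c_n(e))s(y')$ independently with probability $1/2$. By Hoeffding's inequality, fewer than a quarter do so with probability at most $e^{-d|V_n|/16}$.

Since $n\le|V_n|$, there are at most $4^{|V_n|}$ pairs $(\sigma,s)$, and $4e^{-d/16}<1$. So some choice of $c_n$ gives $\mathcal E_{n,\sigma}(s)\ge\|s\|^2/2$ for all these pairs.

Taking coordinates, it suffices to treat real-valued $\eta$. Write $\mathcal E=\mathcal E_{n,\sigma}$ and $\eta=s|\eta|$. Let $m$ be the mean of $|\eta|$, and put $\delta=\|\eta-ms\|$. By (3.2),
$$\delta^2\le2\mathcal E_{n,1}(|\eta|)\le2\mathcal E(\eta).$$
Since $\sqrt{\mathcal E}$ is a seminorm,
$$\|\eta\|\le\|ms\|+\delta\le\sqrt{2\mathcal E(ms)}+\delta\le\sqrt{2\mathcal E(\eta)}+3\delta\le4\sqrt{2\mathcal E(\eta)}.\qquad∎$$

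Fix such functions $c_n$, and extend them multiplicatively to paths. Let $N=\ker(\mathbb F\to\Lambda_0)$. By (F3), $N/[N,N]$ is the free $\mathbb Z\Lambda_0$-module on the relators, so $N/[\mathbb F,N]$ is free abelian on them. Hence there is an $\mathbb F$-conjugation-invariant homomorphism $c:N\to Z$ sending the label of every closed path $\gamma$ in $\Theta'_n$ to $c_n(\gamma)$. The group
$$\Lambda=(\mathbb F\times Z)/\{(r,c(r)):r\in N\}$$
is a central extension of $\Lambda_0$ by $Z$. Write $g\mapsto\bar g$ for the quotient map.

For $y\in V_n$, choose a path $\gamma$ in $\Theta'_n$ from the base vertex to $y$. The element $\tilde y=\operatorname{label}(\gamma)c_n(\gamma)\in\Lambda$ lifts $y$ and does not depend on $\gamma$. For an edge $e=(y,y')$ labelled $s$,
$$\tilde y s=\tilde y'c_n(e). \tag{3.3}$$

The values of $c_n$ on closed paths generate $Z_n$. Otherwise a nontrivial character $\sigma$ would kill them, and $y\mapsto\sigma(c_n(\gamma))$ would be a well-defined function of zero energy, contradicting Lemma 3.4. Thus $\Lambda$ is generated by $S$.

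## 4. Proof of Theorem D

### 4.1. One tensor factor

Let $\tau$ be a state on $D$ invariant under both $\operatorname{Ad}w_i$. Extending $\tau$ and averaging gives, for each $i$, an $\operatorname{Ad}w_i$-invariant state $\psi_i$ on $B$ with $\psi_i|_D=\tau$.

In the GNS space of $\psi_i$, right multiplication by $w_i$ is a unitary commuting with $B$. Represent the coordinate function $\zeta\in C(\mathbb T)$ by this unitary. The cyclic vector then gives a state $\rho_i$ on $B\otimes C(\mathbb T)$ with
$$\rho_i|_D=\tau,\qquad\rho_i(|w_i\otimes1-1\otimes\zeta|^2)=0. \tag{4.1}$$

**Lemma 4.1.** There are $u=u^*\in B$ and $C\ge1$ such that, for all $\zeta\in\mathbb T$,
$$u+C|w_1-\zeta|^2\ge1,\qquad -u+C|w_2-\zeta|^2\ge1 .$$

*Proof.* The $\operatorname{Ad}w_1$-invariant states and the $\operatorname{Ad}w_2$-invariant states of $B$ form disjoint weak\* compact convex sets. By Hahn–Banach, there is a self-adjoint $u$ with value at least $2$ on the first set and at most $-2$ on the second.

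If the first inequality failed for every $C$, there would be states $\phi_m$ and scalars $\zeta_m\in\mathbb T$ with $\phi_m(u)+m\phi_m(|w_1-\zeta_m|^2)<1$. A cluster point $(\phi,\zeta)$ satisfies $\phi(u)\le1$ and $\phi(|w_1-\zeta|^2)=0$. The latter makes $\phi$ invariant under $\operatorname{Ad}w_1$, a contradiction. The second inequality is proved in the same way. ∎

Put $M=\|u\|+16C$, and carry out Section 3 with
$$\sqrt d\ge2048M^2. \tag{4.2}$$
This is the only dependence of the groups on $D\subset B$, which proves the last sentence of Theorem D.

### 4.2. The algebra

Let $I=\iota(\Lambda_0)(\{1\}\cup\mathsf A)\subset\Lambda_1$. Let $\mathcal C$ be the finite set of subsets of $S^{\pm1}$ with at most $d$ elements, given any cyclic group structure. Consider the compact abelian group
$$\Omega=(\mathbb T^{\mathsf A}\times\mathcal C)^{\Lambda_0},$$
with coordinates $\zeta_{v,a}$ and $\operatorname{col}_v$ for $v\in\Lambda_0$ and $a\in\mathsf A$.

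The group $\Lambda$ acts on $I$ and $\Omega$ through left translation by $\Lambda_0$. The group $\Gamma=\widehat\Omega\rtimes\Lambda$ is finitely generated, and it acts on $I$ through $\Lambda$ with at most five orbits. With $\mathcal B=B^{\otimes I}\otimes C(\Omega)$ and $\mathcal D=D^{\otimes I}\otimes C(\Omega)$, we have
$$\mathcal A=B^{\otimes I}\rtimes_r\Gamma=\mathcal B\rtimes_r\Lambda,\qquad D^{\otimes I}\rtimes_r\Gamma=\mathcal D\rtimes_r\Lambda .$$
Write $\beta$ for the action of $\Lambda$, $\lambda_g$ for the implementing unitaries, and $E:\mathcal A\to\mathcal B$ for the canonical expectation. Write $b^{(i)}$ for $b\in B$ placed at the site $i\in I$.

Let $\sigma_n$ be the character of $\langle\epsilon_0,\ldots,\epsilon_n\rangle$ that is trivial on $Z_n$ and has $\sigma_n(\epsilon_0)=-1$. Extend it by zero to a function on $\Lambda$. Put
$$p=\tfrac12(1-\lambda_{\epsilon_0}),\qquad p_n=2^{-n-1}\sum_g\sigma_n(g)\lambda_g .$$
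These are central projections in $\mathcal A$, with $p_n\le p$. By (3.1), the $p_n$ are mutually orthogonal. Their traces $2^{-n-1}$ sum to the trace $1/2$ of $p$, so $\sum_np_n=p$ in $L\Gamma$.

Given a point of $\Omega$, call the edge $(v,vs)$ of $\operatorname{Cay}(\Lambda_0)$ *open* if $s\in\operatorname{col}_v$ and $s^{-1}\in\operatorname{col}_{vs}$. Every vertex meets at most $d$ open edges. Let $e_s\in C(\Omega)$ be the indicator that the edge $(1,s)$ is open.

For $a=a_i^{\pm1}$, write $w_a=w_i$ and $\rho_a=\rho_i$. Define elements of $\mathcal D\rtimes_r\Lambda$ by
$$h=1-\frac1d\sum_{s\in S}(e_s\lambda_s+\lambda_s^*e_s),\qquad k=\sum_{a\in\mathsf A}|w_a^{(a)}-\zeta_{1,a}|^2,\qquad H=Ck+256M^2h .$$

### 4.3. Low energy determines parity

**Proposition 4.2.** We have $H\ge0$, and for every $n$,
$$p_n\big(H+(-1)^{n+1}u^{(1)}\big)\ge\tfrac14p_n .$$

*Proof.* Put $U=(-1)^{n+1}u^{(1)}+Ck\in\mathcal B$. Then $\|U\|\le M$.

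*Step 1: averaging over $V_n$.* Let $i=1$ if $n$ is odd and $i=2$ if $n$ is even. If $y^*$ is the matching partner of $y\in V_n$, then $\iota(y^*)=y\,a(y)$ for some $a(y)\in\{a_i^{\pm1}\}$. Discarding the other positive terms of $k$ and using Lemma 4.1, we get
$$\sum_{y\in V_n}\beta_y(U)\ge\sum_{y\in V_n}\Big((-1)^{n+1}u^{(\iota(y^*))}+C\big|w_i^{(\iota(y^*))}-\zeta_{y,a(y)}\big|^2\Big)\ge|V_n|. \tag{4.3}$$

*Step 2: representations.* Represent $B^{\otimes I}$ faithfully on $\mathcal H$. Evaluation at a point of $\Omega$ extends this to a representation of $\mathcal B$. The associated regular representation on $\ell^2(\Lambda,\mathcal H)$ is
$$(b\xi)(g)=\beta_g(b)\xi(g),\qquad(\lambda_{g'}\xi)(g)=\xi(gg').$$
As the point varies, these representations form a faithful family for $\mathcal A$.

The Fourier transform in $Z$ decomposes each of them over $\sigma\in\widehat Z$. The fibre at $\sigma$ consists of the functions with $\xi(g\epsilon)=\sigma(\epsilon)\xi(g)$ for $\epsilon\in Z$ that are square summable over $\Lambda_0$. All elements under consideration are finitely supported, so it suffices to prove the inequalities in these fibres.

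In every fibre, $d(1-h)$ is a signed adjacency operator of a graph of degree at most $d$. Hence $h\ge0$ and $H\ge0$.

Now fix a fibre where $p_n=1$. Then $\sigma(\epsilon_0)=-1$ and $\sigma|_{Z_n}=1$. By (3.1), $\sigma|_{Z_m}\ne1$ for all $m\ne n$.

*Step 3: removing the tree.* Let $h_0$ be obtained from $h$ by omitting the edges of the tree $\mathsf T$ of Lemma 3.2. The signed adjacency operator of the open tree edges has the form $L+L^*$. Here $L\xi(v)$ is, up to sign, the value of $\xi$ at the parent of $v$ if that edge is open, and zero otherwise. Each vertex has at most $d$ open edges to children, so $\|L\|\le\sqrt d$. Thus
$$\|h-h_0\|\le2/\sqrt d. \tag{4.4}$$

By Lemma 3.2, $U+256M^2h_0$ is block diagonal. Its blocks are the sets $W_R$ and the remaining single vertices. We claim that every block is at least $1/2$. For a single vertex this is clear, since $h_0=1$ there.

*Step 4: the blocks $W_R$.* Let $\xi$ be supported over $W_R$, where $R$ has level $m$. Write $R(y)=\bar gy$ with $g\in\Lambda$, and put $\eta(y)=\xi(g\tilde y)$ for $y\in V_m$. Then $\|\eta\|=\|\xi\|$. By (3.3), for certain $t_e\in\{0,1\}$,
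$$\langle\xi,h_0\xi\rangle=\frac1d\sum_{e=(y,y')\in\Theta'_m}\Big(\|\eta(y)\|^2+\|\eta(y')\|^2-2t_e\sigma(c_m(e))\operatorname{Re}\langle\eta(y),\eta(y')\rangle\Big).$$
Comparing term by term gives $\langle\xi,h_0\xi\rangle\ge\frac12\mathcal E_{m,\sigma}(\eta)$.

If $m\ne n$, Lemma 3.4 gives $256M^2\langle\xi,h_0\xi\rangle\ge4M^2\|\xi\|^2$. The claim follows because $4M^2-M\ge1/2$.

If $m=n$, write $\eta_0=P\eta$ and $\eta_1=\eta-\eta_0$. By (3.2),
$$256M^2\langle\xi,h_0\xi\rangle\ge4M^2\|\eta_1\|^2.$$
The operator $U$ acts on $\eta$ as multiplication by $y\mapsto\beta_g\beta_y(U)$. By (4.3), the compression of this multiplication operator to the constants is at least $1$. Therefore
$$\langle\xi,U\xi\rangle\ge\|\eta_0\|^2-2M\|\eta_0\|\|\eta_1\|-M\|\eta_1\|^2\ge\tfrac12\|\eta\|^2-4M^2\|\eta_1\|^2 .$$
Adding the two estimates proves the claim.

Finally, (4.2) and (4.4) give
$$U+256M^2h\ge\tfrac12-512M^2/\sqrt d\ge\tfrac14.\qquad∎$$

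We can now construct $x$ and $z$. Let $J_{\rm odd}$ and $J_{\rm even}$ be the closed ideals of $p\mathcal A$ annihilated by all $p_n$ with $n$ odd, respectively even.

The quotient $p\mathcal A/J_{\rm odd}$ embeds in $\prod_{n\text{ odd}}p_n\mathcal A$. So Proposition 4.2 gives $H+u^{(1)}\ge1/4$ in this quotient. Likewise $H-u^{(1)}\ge1/4$ in $p\mathcal A/J_{\rm even}$. Both inequalities hold modulo the closed ideal $J_{\rm odd}+J_{\rm even}$, so $H\ge1/4$ modulo that ideal.

With $f(t)=\max(0,1-4t)$, it follows that
$$x:=pf(H)\in J_{\rm odd}+J_{\rm even}.$$
This is a positive contraction in $\mathcal D\rtimes_r\Lambda$. Choose $z\in J_{\rm even}$ with $x-z\in J_{\rm odd}$. Then $p_nz=p_nx$ for odd $n$ and $p_nz=0$ for even $n$.

### 4.4. The subalgebra does not detect parity

**Proposition 4.3.** There are states $\omega_n$ on $\mathcal A$ with $\omega_n(p_n)=1$ and $\omega_n(H)=0$ whose restrictions to $\mathcal D\rtimes_r\Lambda$ converge weak\*.

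*Proof.* Define a product state $\Psi_n$ on $\mathcal B$ as follows.

- For $(y,a)\in V_n\times\mathsf A$, use $\rho_a$ on the pair formed by the site $ya$ and the circle $(y,a)$. These pairs are disjoint by Lemma 3.3.
- Use $\psi_1$ on all other sites, and evaluation at $1$ on all other circles.
- Evaluate $\operatorname{col}_v$ at the set of letters readable from $v$ in $\Theta'_n$ if $v\in V_n$, and at $\emptyset$ otherwise.

Put $v_n=\sum_{y\in V_n}\lambda_{\tilde y}p_n$ and
$$\omega_n(\cdot)=2^{n+1}|V_n|^{-1}\Psi_n\big(E(v_n\,\cdot\,v_n^*)\big).$$
This functional is positive. For $b\in\mathcal B$ and $g\in\Lambda$,
$$\omega_n(b\lambda_g)=\frac1{|V_n|}\sum_{\substack{y,y'\in V_n\\ y'=y\bar g}}\Psi_n(\beta_y(b))\,\sigma_n(\tilde yg\tilde y'^{-1}). \tag{4.5}$$
In particular, $\omega_n(p_n)=\omega_n(1)=1$.

By (4.1), $\omega_n(k)=0$. By (3.3), $\omega_n(e_s\lambda_s)$ is the number of edges of $\Theta'_n$ labelled $s$, divided by $|V_n|$. These numbers sum to $d/2$, so $\omega_n(h)=0$. Thus $\omega_n(H)=0$.

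For convergence, fix $g\in\Lambda$ and an elementary tensor $b\in\mathcal D$. Choose $r\ge|\bar g|$ such that the $C(\Omega)$-part of $b$ involves only coordinates $v$ with $|v|\le r$. We show that, for large $n$, the contribution of $y$ to (4.5) is a function of $\mathcal W_n^{r+1}(y)$ that does not depend on $n$.

By (F1), for $|v|\le r$ we have $yv\in V_n$ exactly when a word in $\mathcal W_n^r(y)$ represents $v$. So $\mathcal W_n^{r+1}(y)$ determines the set
$$Y=\{v:|v|\le r,\ yv\in V_n\}$$
and the colours at $yv$ for $|v|\le r$. In particular, it determines whether $y$ contributes to (4.5).

Consider first the factor $\Psi_n(\beta_y(b))$. For $v\in Y$ and $a\in\mathsf A$, the tensor factors of $b$ at the site $va$ and the circle $(v,a)$ are evaluated together by $\rho_a$. Every other site is either unpaired, or paired with a circle on which $b$ has the factor $1$. In both cases its factor is evaluated by $\tau$, because it lies in $D$ and $\psi_1|_D=\rho_1|_D=\rho_2|_D=\tau$. The remaining circle factors are evaluated at $1$. So $\Psi_n(\beta_y(b))$ depends only on $Y$ and the colours.

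For the second factor, choose a word $w\in\mathcal W_n^r(y)$ representing $\bar g$. Then $gw^{-1}\in Z$, and (3.3) gives $\tilde yg\tilde y'^{-1}\in gw^{-1}Z_n$. So this factor equals $\sigma_n(gw^{-1})$. Only finitely many words $w$ occur. For large $n$ the factor therefore equals $\sigma_\infty(gw^{-1})$, where $\sigma_\infty$ is the character with $\sigma_\infty(\epsilon_0)=-1$ and $\sigma_\infty(\epsilon_j)=1$ for $j\ge1$.

The distributions of $\mathcal W_n^{r+1}(y)$ converge by step 2 of §3.1. Hence $\omega_n(b\lambda_g)$ converges. These elements span a dense subspace of $\mathcal D\rtimes_r\Lambda$. ∎

Since $H\ge0$ and $\omega_n(H)=0$, we have $\omega_n(x)=f(0)=1$. Thus $\omega_n(z)=1$ for odd $n$ and $\omega_n(z)=0$ for even $n$. If $b\in\mathcal D\rtimes_r\Lambda$ and $\ell=\lim_n\omega_n(b)$, then
$$\|z-b\|\ge\max(|1-\ell|,|\ell|)\ge\tfrac12.$$
This proves Theorem D. ∎

## 5. Proofs of Theorems B and C

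### 5.1. Two obstructed inclusions

Fix $0<q<1$, and let $\mathsf a,\mathsf c$ be the standard generators of $C(SU_q(2))$. The fundamental character is $\mathsf a+\mathsf a^*$. The coproduct and the modular group of the Haar state satisfy
$$\Delta(\mathsf c)=\mathsf c\otimes\mathsf a+\mathsf a^*\otimes\mathsf c,\qquad\sigma^\varphi_s(\mathsf a)=q^{-2is}\mathsf a,\qquad\sigma^\varphi_s(\mathsf c)=\mathsf c. \tag{5.1}$$

Let $\mathbb H$ be the free product quantum group [Wa1] whose reduced algebra is the reduced free product
$$C(\mathbb H)=C(SU_q(2))*_rC(\mathbb T)$$
with respect to the Haar states. Let $\varphi$ be its Haar state, and $t$ the group-like generator of $C(\mathbb T)$.

**Lemma 5.1.** The following inclusions are obstructed:

1. the closed span of the characters of $\mathbb H$, inside $C(\mathbb H)$;
2. $\Delta(C(\mathbb H))\subset C(\mathbb H)\otimes C(\mathbb H)$.

*Proof.* We begin with Powers' averaging argument. On the free product Hilbert space, let $e$ project onto the reduced words beginning with a letter from $SU_q(2)$. The projections $t^jet^{-j}$ are mutually orthogonal. If $b\in C(SU_q(2))$ and $\varphi(b)=0$, then $b=eb+(1-e)be$. So for any contractions $y_j$,
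$$\Big\|\sum_{j=1}^mt^jbt^{-j}\otimes y_j\Big\|\le2\sqrt m\,\|b\|.$$
Consequently, every $\operatorname{Ad}t$-invariant state on $C(\mathbb H)$ restricts to $\varphi$ on $C(SU_q(2))$. Applying the estimate in each leg, every $\operatorname{Ad}(t\otimes t)$-invariant state restricts to $\varphi\otimes\varphi$ on $C(SU_q(2))^{\otimes2}$.

Recall that $\operatorname{Ad}w$ preserves a faithful normal state exactly when the modular group fixes the unitary $w$. If $w=e^{ib}$ with $b=b^*$ and $\|b\|\le2<\pi$, this means that the modular group fixes $b$.

For (1), take $w_1=t$ and $w_2=e^{i(\mathsf a+\mathsf a^*)}$. The Haar state is tracial on the character algebra, so it is invariant there under both. By (5.1), $\operatorname{Ad}w_2$ does not preserve $\varphi$ on $C(SU_q(2))$. So no state on $C(\mathbb H)$ is invariant under both.

For (2), take $w_1=\Delta(t)=t\otimes t$ and $w_2=\Delta(e^{i(\mathsf c+\mathsf c^*)})$. The modular group of $\mathbb H$ fixes $t$ and $\mathsf c$, so $\varphi\circ\Delta^{-1}$ is an invariant state on the subalgebra. By (5.1), $\sigma_s^\varphi\otimes\sigma_s^\varphi$ does not fix $\Delta(\mathsf c+\mathsf c^*)$ for all $s$. So no state on the larger algebra is invariant under both. ∎

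### 5.2. Proof of Theorem B

Apply Theorem D to both inclusions, with the same $\Gamma$ and $I$. Give $\mathcal O(\mathbb H)^{\odot I}\rtimes\Gamma$ the coproduct of $\mathbb H$ on each tensor factor, with the elements of $\Gamma$ group-like. This defines a compact quantum group $\mathbb K$, by the tensor and crossed product constructions of [Wa2].

The Haar state is the composition of $\varphi^{\otimes I}$ with the canonical expectation. It is faithful on the reduced crossed product, so
$$C(\mathbb K)=C(\mathbb H)^{\otimes I}\rtimes_r\Gamma .$$
Since $\Gamma$ is finitely generated and has finitely many orbits on $I$, $\mathbb K$ is a compact matrix quantum group. Its irreducible representations are $(\bigotimes_iU_i)\lambda_g$, with $g\in\Gamma$ and $U_i\in\operatorname{Irr}(\mathbb H)$ almost all trivial.

**(1)** For the first inclusion, $D^{\otimes I}\rtimes_r\Gamma$ is therefore exactly the closed span of the characters of $\mathbb K$. Theorem D gives $z\in C(\mathbb K)$ at distance at least $1/2$ from it.

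By (1.1), $z=Qx$ in $L^\infty(\mathbb K)$, so $z$ is a positive contraction. The cocommutative elements of $L^\infty(\mathbb K)$ form a von Neumann algebra containing both $L\Gamma$ and $x$. Hence $z$ is cocommutative.

**(2)** For the second inclusion, the diagonal embedding $\Gamma\subset\Gamma\times\Gamma$ gives
$$B^{\otimes I}\rtimes_r\Gamma\subset\big(C(\mathbb H)^{\otimes I}\otimes C(\mathbb H)^{\otimes I}\big)\rtimes_r(\Gamma\times\Gamma)=C(\mathbb K)\otimes C(\mathbb K).$$
This identifies $D^{\otimes I}\rtimes_r\Gamma$ with $\Delta(C(\mathbb K))$. Write $x=\Delta(x_0)$, and put $y=Qx_0\in L^\infty(\mathbb K)$. By (1.1), $\Delta(y)=z\in C(\mathbb K)\otimes C(\mathbb K)$. Since $z\notin\Delta(C(\mathbb K))$, we have $y\notin C(\mathbb K)$.

**(3)** Let $R$ be the unitary antipode of $\mathbb K$. Put $\phi(b)=\overline{R(b^*)}$ and $j=(\mathrm{id}\otimes\phi)\Delta$. The map $\phi$ takes $C(\mathbb K)$ onto its conjugate algebra.

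For the action of $\mathbb K$, $j$ is an isomorphism $L^\infty(\mathbb K)\to L^\infty_\square$ taking $\mathcal O(\mathbb K)$ onto $\mathcal O_\square$ [DR, Example 4.1 and Proposition 5.2]. For the action of $\mathbb K^{\mathrm{op}}\times\mathbb K$, $j$ identifies the cocommutative elements with $L^\infty_\square$, and the span of the characters with $\mathcal O_\square$ [DR, §5.2].

Applying $j$ to the elements in (2) and (1), respectively, gives elements of $C_\square\setminus C_{\mathcal O}$. ∎

### 5.3. Proof of Theorem C

Take $D=C_r^*(F_2)\subset B=C_u^*(F_2)$, with $w_1,w_2$ the free generators. The trace on $D$ is invariant under both. An invariant state on $B$ would restrict to an invariant mean on $\ell^\infty(F_2)$. So the inclusion is obstructed.

Apply Theorem D, and put $N=\bigoplus_IF_2$ and $G=N\rtimes\Gamma$. The group $G$ is finitely generated.

The algebra $B^{\otimes I}$ acts faithfully on $\ell^2(N)$, where the action of $\Gamma$ is implemented by permutation unitaries $V_g$. By Fell absorption,
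$$b\mapsto b\otimes1,\qquad g\mapsto V_g\otimes\lambda_g$$
is a faithful representation of $B^{\otimes I}\rtimes_r\Gamma$ on $\ell^2(N)\otimes\ell^2(\Gamma)=\ell^2(G)$. It restricts to the left regular representation of $G$, and it sends each copy of $\ell^\infty(F_2)$ into $\ell^\infty(G)$.

Its image therefore lies in $C_u^*(G)$, and the image of $D^{\otimes I}\rtimes_r\Gamma$ is $C_r^*(G)$. By (1.1), $z=Qx\in LG$. Hence
$$z\in\big(C_u^*(G)\cap LG\big)\setminus C_r^*(G).\qquad∎$$

These constructions rely on groups containing expanders. They do not decide whether a counterexample exists with $C(\mathbb K)$, or $G$, exact.
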